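# Pure-State Conversion with Dynamic Lifting: Unbounded Rounds and Undecidability for Three Parties

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study the deterministic conversion of one pure quantum state into another by local operations and classical communication (LOCC). With two parties, one round suffices and Nielsen's theorem decides convertibility. We first give a conversion between pure tripartite states that succeeds with probability one, but that no protocol with a bounded number of rounds performs. Next, we show that convertibility of pure tripartite states is undecidable, for a fixed dimension and a fixed target. This holds for every notion of LOCC between finite rounds and vanishing error. Our approach resembles the semantics of dynamic lifting of Lee, Perrelle, Valiron and Xu: a protocol denotes a family of branches. We show that this family can be forced to carry a prescribed classical result, even though all branches return the same state.

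## 1 Introduction

In distributed quantum computation, several parties each hold a part of an entangled state. A party can measure its own part and broadcast the outcome, and later operations may depend on the outcomes seen so far. This is the LOCC model [5]. In programming terms, one classical host drives several quantum co-processors. Each round is a *dynamic lifting*: a measurement result leaves a co-processor and enters the control flow of the host.

The basic question in this model is whether a pure state $\psi$ can be turned with certainty into a pure state $\varphi$. For two parties, one round is enough [16] and the answer is given by majorization [20]. For three or more parties, two questions have remained open.

1. Does a bounded number of rounds always suffice?
2. Is there an effective criterion extending Nielsen's theorem?

Criteria exist for special classes, such as states of tensor rank two [23]. Gour and Wallach [8] relate separable conversions to the symmetries of the state, but separable operations are stronger than LOCC even on pure states [11]. Finite-round conversions are studied in [7, 14, 21], where some are shown to need intermediate probabilistic steps. These works and [10] leave the first question open. Unboundedly many rounds are known to be necessary for producing an ensemble of states [4, 15] and for implementing a measurement [6]. Both tasks have several distinguishable results.

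To see why this matters, consider the loop in Eq. (1), a classical example [1, 22] also used in secure computation [3]. Alice and Bob each hold a number. In turn, one of them adds $\pm2$ at random to their own number. The left outcome stops the loop and the right outcome continues it.

$$
\begin{aligned}
(-1,-1)&\xrightarrow{A}(-3,-1)\mid(1,-1), &\qquad (1,-1)&\xrightarrow{B}(1,-3)\mid(1,1),\\
(1,1)&\xrightarrow{A}(3,1)\mid(-1,1), & (-1,1)&\xrightarrow{B}(-1,3)\mid(-1,-1).
\end{aligned}\tag{1}
$$

The loop stops with probability one, yet no finite tree of mean-preserving moves ends only in its four exits. The example depends on where the exits are placed. In a conversion between pure states we cannot place them freely: all branches return the same state, so the exits form a single orbit of a symmetry group. Our goal is to remove this obstacle.

**Contributions.** Our view of protocols resembles that of Lee, Perrelle, Valiron and Xu [13]. They represent a computation with dynamic lifting as a tree, and interpret it in a branching monad, as a family of quantum operations indexed by classical parameters. The branches are never summed. Seen in this way, a pure-state conversion does have a classical result, namely the symmetry applied along the branch.

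Our main construction makes that result arbitrary. For any finite rational set of exits, we build pure tripartite states whose conversion protocols match the trees ending in those exits, up to three rounds (Theorem 10). All these states are equivalent to a GHZ state under invertible local operators. Both questions then have a negative answer (Corollary 11 and Theorem 15). Moreover, for one fixed target, every integer occurs as the optimal number of rounds (Corollary 16).

## 2 Protocols, Splitting Trees and Hulls

In this section, we define protocols and the classical trees in which they will be interpreted. All spaces are finite-dimensional, and $i$ ranges over the parties $A,B,C$.

### 2.1 Protocols

A protocol is a distributed version of a quantum channel in the sense of [13]. It is a finitely branching, possibly infinite, tree built from

$$Q\ ::=\ \mathrm{end}(\Lambda_A,\Lambda_B,\Lambda_C)\ \mid\ \mathrm{meas}_i(L_1:Q_1,\ \dots,\ L_k:Q_k).$$

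At a meas-node, party $i$ measures with Kraus operators $L_j$, where $\sum_jL_j^\dagger L_j=1$. On outcome $j$ the host continues with $Q_j$. At a leaf, each party applies a local channel $\Lambda_i$. General local instruments take this form if the parties keep their environments until the end. For a bounded number of rounds, finite branching is no restriction [5].

**Definition 1 (Conversion).** For pure states $\psi$ and $\varphi$, we write

- $\psi\to_r\varphi$ if a protocol of depth at most $r$, run on $\psi$, outputs $\varphi$ at every leaf of non-zero probability;
- $\psi\to_{\rm fin}\varphi$ if this holds for some $r$;
- $\psi\to_\omega\varphi$ if a possibly infinite protocol reaches a leaf and outputs $\varphi$ with probability one;
- $\psi\to_{\rm cl}\varphi$ if finite protocols reach fidelity arbitrarily close to 1 with $\varphi$.

Each relation implies the next. Conversion by the infinite-round class of [5] lies between the last two.

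### 2.2 Splitting Trees

A *configuration* is a compact subset $K$ of a product $V_A\times V_B\times V_C$ of real vector spaces. We omit $V_C$ when it is $\{0\}$.

A *splitting tree* is a finitely branching tree whose nodes $u$ have a label $z(u)$ in this product and a weight $w(u)>0$. The root has weight 1. At each inner node $u$, one party is chosen, and the labels of the children $u'$ differ from $z(u)$ only in that party's component. We require

$$w(u)=\sum_{u'}w(u'),\qquad w(u)z(u)=\sum_{u'}w(u')z(u').$$

The *law* of the tree is the weighted family of its leaf labels, read as a measure. This is a weighted form of the branching monad of [13]: grafting trees on leaves is its multiplication.

**Definition 2 (Hulls).** A point $z$ belongs to

- $\mathrm{hull}_r(K)$ if it labels the root of a tree of depth at most $r$ with all leaves in $K$;
- $\mathrm{hull}_{\rm fin}(K)$ if this holds for some $r$;
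- $\mathrm{hull}_\omega(K)$ if it labels the root of a tree with bounded labels whose law is a probability measure on $K$;
- $\mathrm{hull}_{\rm cl}(K)$ if it labels the roots of finite trees, with uniformly bounded labels, whose laws converge weakly to a measure on $K$.

We write $\mathrm{hull}_*$ in statements valid for each of these. In every case, $z$ is the barycentre of the law or of the limit law. In the first three cases, each label is the barycentre of the leaves below it, so it lies in the convex hull of $K$.

**Example 3.** Let $K_0$ consist of the four exits of Eq. (1). The loop shows that $(-1,-1)\in\mathrm{hull}_\omega(K_0)$. No two exits share a coordinate. A node whose children all lie in $K_0$ therefore has the same label as its children. By induction, $\mathrm{hull}_{\rm fin}(K_0)=K_0$.

### 2.3 Properties of Hulls

A *local map* is a product $f_A\times f_B\times f_C$ of affine maps.

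**Lemma 4 (Transfer).** *Let $f$ be a local map.*

1. *If $f(K)\subseteq K'$, then $f(\mathrm{hull}_*K)\subseteq\mathrm{hull}_*K'$.*
2. *If $f(K)\subseteq\mathrm{hull}_sK'$, then $f(\mathrm{hull}_rK)\subseteq\mathrm{hull}_{r+s}K'$ and $f(\mathrm{hull}_\omega K)\subseteq\mathrm{hull}_\omega K'$.*
3. *Let $\theta$ be affine and non-negative on $K$. If $z\in\mathrm{hull}_*K$ and $\theta(z)=0$, then $z\in\mathrm{hull}_*(K\cap\{\theta=0\})$.*

*Proof.* For (1), apply $f$ to all labels. For (2), also graft a tree of depth at most $s$ on each leaf. For (3), a probability measure on $K$ with barycentre $z$ is supported on $\{\theta=0\}$. ∎

Call a function *admissible* for $K$ if it is continuous, non-negative, convex in each party's component separately, and zero on $K$. The *envelope* $Z$ of $K$ is the common zero set of the admissible functions. It is compact, since the distance to the convex hull of $K$ is admissible. A function is *multi-affine* if it is affine in each party's component. The last item below is a form of the known locality of such envelopes [12, 17].

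**Lemma 5 (Envelope).** *Let $\Phi$ be multi-affine.*

1. *$\mathrm{hull}_{\rm cl}(K)\subseteq Z$.*
2. *If $\Phi$ vanishes on $K$, it vanishes on $Z$.*
3. *Let $Z=Y\cup Y'$ with $Y,Y'$ closed. If $\Phi\ge0$ on $Y\cap Y'$ and on $Y\cap K$, then $\Phi\ge0$ on $Y$.*

*Proof.* For (1), the value of an admissible function at the root of a finite tree is at most its integral against the law, and these integrals tend to 0. For (2), $|\Phi|$ is admissible.

For (3), suppose that $\Phi(z)<-\delta<0$ for some $z\in Y$. The compact sets $F=Y\cap\{\Phi\le-\delta\}$ and $F'=Y'\cap\{\Phi\le-\delta\}$ are disjoint. Choose a bounded open set $N\supseteq F$ whose closure avoids $F'$. The compact set $\partial N\cap\{\Phi\le-\delta\}$ avoids $Z$, so a finite sum $h$ of admissible functions is positive on it. After scaling $h$, we have $-\Phi-\delta-h<0$ on $\partial N$.

To obtain a convex function, we replace $h$ by an argument on trees. Fix a product $R$ of compact balls containing $\overline N$ and $Z$ in its interior. For $x\in R$, let $e(x)$ be the infimum of the expected distance from the leaves to $K$, over finite trees rooted at $x$ with labels in $R$. Appendix A.1 shows that $R$ can be chosen so that $e(z)=0$, and derives a contradiction from the existence of $N$ and $h$. ∎

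## 3 From Configurations to Pure States

In this section, we fix a finite, non-empty set $K$ of rational points of the box $[-1,1]^\alpha\times[-1,1]^\beta$, and we turn it into a conversion problem.

**Our proposal.** There are three steps. (1) We realize $K$ inside an orbit of a finite abelian group. The third party holds a certificate that the exit lies in $K$, and the mean of this certificate does not depend on the exit. (2) We realize that orbit inside the orbit of three matrices under symmetries of the GHZ state. (3) We show that protocols are splitting trees over such matrices.

### 3.1 Hiding the Exits in a Group

Let $\Gamma$ be a finite vector space over $\mathbb F_2$. Give each party a set $X_i$ of non-trivial characters $\Gamma\to\{\pm1\}$, and write $X_i(\gamma)=(\chi(\gamma))_{\chi\in X_i}$. This defines the configuration

$$T=\{(X_A(\gamma),X_B(\gamma),X_C(\gamma)):\gamma\in\Gamma\}.$$

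**Lemma 6 (Hiding).** *One can choose $\Gamma$ with $|\Gamma|>2$, the sets $X_i$, and a rational local map $\sigma$ sending the box into $\prod_i[-1,1]^{X_i}$, so that*

1. *$\sigma(K)\subseteq\mathrm{hull}_3(T)$;*
2. *$\sigma(z)\in\mathrm{hull}_*(T)$ implies $z\in\mathrm{hull}_*(K)$.*

*Proof.* Choose $k$ such that every coordinate of every point of $K$ is an average of $k$ signs. Let $\mathrm{rep}$ repeat each coordinate $k$ times, and let $\mathrm{avg}$ average each group of $k$ coordinates. Put $d=k(\alpha+\beta)$ and

$$S=\{x\in\mathbb F_2^d:\mathrm{avg}((-1)^x)\in K\}.$$

Let $f$ be a polynomial over $\mathbb F_2$ of degree at most $d$ with zero set $S$. We split $x$ into $d+1$ shares, as in [2]. Each monomial of $f(u_0+\dots+u_d)$ misses at least one of the shares $u_j\in\mathbb F_2^d$. Hence

$$f(u_0+\dots+u_d)=\sum_{j=0}^df_j(u),\qquad f_j\text{ independent of }u_j.$$

Let $\Gamma$ consist of the tuples $\gamma=(u_0,\dots,u_d,t_0,\dots,t_d)$ with $t_j\in\mathbb F_2$ and $\sum_jt_j=0$. Define the linear maps

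$$x(\gamma)=\sum_ju_j,\qquad \mathrm{view}_j(\gamma)=((u_l)_{l\ne j},\,t_j).$$

The $d$ coordinates of $(-1)^{x(\gamma)}$ are characters. The first $k\alpha$ form $X_A$ and the others form $X_B$. The set $X_C$ consists of the non-trivial characters that factor through some $\mathrm{view}_j$.

Let $\theta(\gamma)$ be the number of $j$ with $t_j\ne f_j(u)$. It is a sum of functions of single views. By Fourier expansion, it is therefore an affine function of $X_C(\gamma)$. If $\theta(\gamma)=0$, then $f(x(\gamma))=\sum_jt_j=0$, so $x(\gamma)\in S$.

For $x\in S$, draw the shares uniformly subject to $\sum_ju_j=x$, and set $t_j=f_j(u)$. This gives a random element $\gamma_x\in\Gamma$ with $\theta(\gamma_x)=0$. Any $d$ of the shares are independent and uniform, so the distribution of each view does not depend on $x$. Thus $c=\mathbb E\,X_C(\gamma_x)$ does not depend on $x$, and $\theta(c)=0$. We set $\sigma(z)=(\mathrm{rep}(z),c)$.

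For (1), let $(a,b)\in K$. Alice splits $\mathrm{rep}(a)$ uniformly into the sign vectors whose averages are $a$. Bob does the same with $b$. Their components now form $(-1)^x$ for some $x\in S$. The third party splits $c$ according to $X_C(\gamma_x)$, and all leaves lie in $T$.

For (2), apply Lemma 4(3) to $\theta$. Then apply Lemma 4(1) to the local map that averages the first two components and forgets the third. ∎

### 3.2 Gram Matrices

Let $n=|\Gamma|$, and index $n\times n$ matrices by $\Gamma$. Fix a bijection $\iota:\Gamma\to\{0,\dots,n-1\}$ with $\iota(0)=0$, and put $W(g,h)=\iota(g+h)$. For $y\in[-1,1]^{X_i}$, let $F_y$ have zero diagonal and off-diagonal entries

$$F_y(g,h)=\sum_{\chi\in X_i}y_\chi\,(\chi(g)+\chi(h)).$$

We define

$$G_i(y)=1+\frac1{4n^2}\Big(W+\frac1{4n^4}F_y\Big),\qquad H_i=G_i(X_i(0)).$$

The entries of $F_y$ are at most $2n$ in absolute value. So $G_i(y)$ is symmetric, has unit diagonal and positive entries, and satisfies $\|G_i(y)-1\|\le1/4$. Row $g$ of $F_y$ sums to $(n-2)\sum_\chi y_\chi\chi(g)$, so the affine map $G_i$ is injective. Moreover,

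$$G_i(X_i(\gamma))(g,h)=H_i(g+\gamma,h+\gamma).\tag{2}$$

Write $G=G_A\times G_B\times G_C$. Let $\mathcal O$ be the configuration of triples of Hermitian matrices of the form

$$P_i(g,h)=\overline{d_i(g)}\,d_i(h)\,H_i(\pi g,\pi h),$$

where $\pi$ is one permutation of $\Gamma$ common to all parties, and $|d_i(g)|=1$.

**Lemma 7.** *If $G(y)\in\mathrm{hull}_*(\mathcal O)$, then $y\in\mathrm{hull}_*(T)$.*

*Proof.* Write $\langle W,P\rangle=\mathrm{Re}\sum_{g,h}W(g,h)P(g,h)$, and let

$$\theta(P)=\sum_i\big(\langle W,W\rangle-4n^2\langle W,P_i\rangle\big).$$

The rows of $W$ have equal sums and non-trivial characters have mean zero. Hence $\langle W,F_y\rangle=0$, and $\theta$ vanishes on the image of $G$.

Now let $P\in\mathcal O$. The off-diagonal entries of $W$ and $H_i$ are positive. Replacing $d_i$ by a constant therefore decreases $\theta$, strictly unless $d_i$ was already constant. Assume the $d_i$ are constant, and write $W^\pi(g,h)=W(\pi g,\pi h)$.

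If $W^\pi=W$, then $\pi g+\pi h=g+h$ for all $g,h$. So $\pi$ is a translation, and $P\in G(T)$ by Eq. (2). Otherwise, since these are symmetric integer matrices,

$$\langle W,W\rangle-\langle W,W^\pi\rangle=\tfrac12\langle W-W^\pi,W-W^\pi\rangle\ge1.$$

The term in $F$ changes each summand of $\theta$ by at most $n^2\cdot n\cdot2n/(4n^4)=1/2$, so $\theta(P)>0$.

Thus $\theta\ge0$ on $\mathcal O$, with zero set $G(T)$. Apply Lemma 4(3), and then Lemma 4(1) to affine left inverses of the $G_i$. ∎

### 3.3 Interpreting Protocols

Let $\Omega=\sum_{g\in\Gamma}|g,g,g\rangle$. For a triple $P$ of positive semidefinite matrices, set

$$\mathrm{pr}(P)=\langle\Omega|P_A\otimes P_B\otimes P_C|\Omega\rangle,\qquad \psi(P)=\frac{(\sqrt{P_A}\otimes\sqrt{P_B}\otimes\sqrt{P_C})\,\Omega}{\sqrt{\mathrm{pr}(P)}},$$

where the second expression requires $\mathrm{pr}(P)>0$. This parametrization is standard [8, 21]. Our target is $\varphi=\psi(H_A,H_B,H_C)$.

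**Lemma 8 (From trees to protocols).** *If $y\in\mathrm{hull}_r(T)$, then $\psi(G(y))\to_r\varphi$. The same holds with $\omega$ in place of $r$.*

*Proof.* Apply $G$ to the labels of the tree. When party $i$ splits $P_i$ as a convex combination $\sum_jw_jP_i^j$, it measures with $L_j=\sqrt{w_j}\,(P_i^j)^{1/2}P_i^{-1/2}$. These operators satisfy $\sum_jL_j^\dagger L_j=1$, and the state at a node labelled $P$ is $\psi(P)$.

By Eq. (2), the state at a leaf becomes $\varphi$ when all parties apply the same translation of the basis. The probability of a node is its weight times $\mathrm{pr}(P)/\mathrm{pr}(G(y))$. This ratio is at most $(5/3)^3$. So if the leaves have total weight one, the protocol halts with probability one. ∎

The converse has to cover all protocols, including those that use singular Kraus operators. We prove it in Appendix A.3.

**Lemma 9 (From protocols to trees).** *Let $y\in\prod_i[-1,1]^{X_i}$. If $\psi(G(y))\to_r\varphi$, then $G(y)\in\mathrm{hull}_r(\mathcal O)$. The same holds with $\mathrm{cl}$ in place of $r$.*

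For $z$ in the box, define $\psi_z=\psi(G(\sigma(z)))$. When $z$ is rational, the amplitudes of $\psi_z$ are algebraic numbers computable from $z$.

**Theorem 10 (Embedding).** *For every $z$ in the box and every $r$:*

1. *if $z\in\mathrm{hull}_r(K)$, then $\psi_z\to_{r+3}\varphi$;*
2. *if $z\in\mathrm{hull}_\omega(K)$, then $\psi_z\to_\omega\varphi$;*
3. *if $\psi_z\to_r\varphi$, then $z\in\mathrm{hull}_r(K)$;*
4. *if $\psi_z\to_{\rm cl}\varphi$, then $z\in\mathrm{hull}_{\rm cl}(K)$.*

*Proof.* Items (1) and (2) follow from Lemmas 6(1), 4(2) and 8. Items (3) and (4) follow from Lemmas 9, 7 and 6(2). ∎

**Corollary 11.** *There are pure tripartite states $\psi$ and $\varphi$, of full local rank and related by invertible local operators, such that $\psi\to_\omega\varphi$ holds and $\psi\to_{\rm fin}\varphi$ fails.*

*Proof.* Apply Theorem 10 to Example 3, scaled by $1/3$. ∎

In this example one can take $k=3$, which gives $n=2^{48}$. The protocol exceeds $r$ rounds with probability $O(2^{-r})$.

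## 4 From Programs to Configurations

In this section, we force a splitting tree to run a counter machine. The difficulty is that a party may replace its vector by any mixture with the same mean. We therefore store each counter together with its square, a use of strict convexity also found in [19], and we audit the squares in separate branches.

### 4.1 Cone Programs

**Definition 12.** A *cone program* on $\mathbb R^m$ has finitely many locations. Each location $q$ has finitely many rules

$$(C;\ (q_1,M_1),\dots,(q_k,M_k)),\qquad k\ge0,$$

where $C$ is a rational polyhedral cone, the successors $q_j$ are locations, and the $M_j$ are rational matrices. Two notions are defined inductively.

- A pair $(q,v)$ is *derivable* if, for some rule of $q$, we have $v\in C$ and all pairs $(q_j,M_jv)$ are derivable.
- A linear form $\ell$ is *valid* at $q$ if $\ell=0$, or if for every rule of $q$ there are forms $\ell_j$ valid at $q_j$ with $\ell\ge\sum_j\ell_j\circ M_j$ on $C$.

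Consider a deterministic two-counter machine with an accepting and a rejecting state. We use vectors $(e,c_1,s_1,c_2,s_2)$, and encode the counter values $k_1,k_2$ by $(1,k_1,k_1^2,k_2,k_2^2)$. For $j\in\{1,2\}$, let $N_j$ replace $(c_j,s_j)$ by $(c_j+e,\ s_j+2c_j+e)$, and let $C_j^0=\{c_j=s_j=0,\ e\ge0\}$. The locations are the states of the machine and two audits.

| Location | Rules |
|---|---|
| increment $j$, go to $q'$ | $(\mathbb R^5;\ (q',N_j))$ |
| if counter $j$ is zero go to $q'$, else decrement it and go to $q''$ | $(C_j^0;\ (q',1),(\mathrm{audit}_{3-j},1))$ and $(\{s_j\ge e\};\ (q'',N_j^{-1}),(\mathrm{audit}_{3-j},1))$ |
| accept | $(\mathbb R^5;\ )$ |
| reject | none |
| $\mathrm{audit}_j$ | $(C_j^0;\ )$ and $(\{s_j\ge0\};\ (\mathrm{audit}_j,N_j^{-1}))$ |

**Lemma 13.** *Let $(q,v)$ encode a machine configuration. If the machine accepts from it, then $(q,v)$ is derivable. If the machine rejects, then $\ell(v)<0$ for some $\ell$ valid at $q$.*

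*Proof.* An accepting run gives a derivation, because each audit counts down to zero and stops.

For the second claim, let $\delta_{j,k}=s_j-2kc_j+k^2e$. Then $\delta_{j,k+1}\circ N_j=\delta_{j,k}$. We check by induction on $k\ge0$ that $\delta_{j,k}$ is valid at $\mathrm{audit}_j$. For the first rule, it equals $k^2e\ge0$ on $C_j^0$. For the second, use the zero form if $k=0$, and $\delta_{j,k-1}$ otherwise.

Let $(q^t,k_1^t,k_2^t)$ be the successive configurations of the rejecting run, and put

$$\ell^t=\delta_{1,k_1^t}+\delta_{2,k_2^t}-e.$$

We show by backward induction that $\ell^t$ is valid at $q^t$. The rejecting state has no rule, so every form is valid there. For the rule that the run follows, use $\ell^{t+1}$ at the next state and zero at the audit, if there is one. This gives equality.

For the other rule of a test on counter $j$, use zero at the next state and $\delta_{3-j,k_{3-j}^t}$ at the audit. We need $\delta_{j,k_j^t}-e\ge0$ on the cone of that rule. If $k_j^t\ge1$, the cone is $C_j^0$ and the form is $((k_j^t)^2-1)e$. If $k_j^t=0$, the cone is $\{s_j\ge e\}$ and the form is $s_j-e$.

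Finally, $\ell^0(v)=-1$. ∎

### 4.2 Interpreting Cone Programs

Write $q\to p$ if $p$ is a successor in a rule of $q$, and let $N[q]=\{q\}\cup\{p:q\to p\}$. We normalize the program in two ways, both of which preserve derivability and validity.

First, we scale the matrices by a positive rational so that they map $[-1,1]^m$ into itself. Second, we route each occurrence of a successor through two fresh locations, each with the single rule $(\mathbb R^m;(\text{next},1))$. After this, the successors listed in the rules of $q$ are pairwise distinct and differ from $q$. Also, $|N[q]\cap N[q']|\le1$ whenever $q\ne q'$.

Alice's vector $a$ has one block $a_q\in\mathbb R\times\mathbb R^m$ for each location. We call the first entry of a block its *mass*, and we apply linear forms to the remaining entries. Let $[q,v]$ be the vector whose only non-zero block is $a_q=(1,v)$. Bob's vector $b$ has one coordinate for each location, with unit vectors $\mathbf e_q$. There are two kinds of exits.

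- *Rule exits:* $\big((k+1)[q,v]-\sum_j[q_j,M_jv],\ \mathbf e_q\big)$, for a rule of $q$ and $v\in C\cap[-1,1]^m$.
- *Tick exits:* $\big([p,v],\ 2\mathbf e_q-\mathbf e_p\big)$, for $q\to p$ and $v\in[-1,1]^m$.

Let $K$ be the finite set of exits for which $v$ is a vertex of its polytope. Every exit lies in $\mathrm{hull}_1(K)$.

**Lemma 14.** *Let $v\in[-1,1]^m$ and $z=([q,v],\mathbf e_q)$. If $(q,v)$ is derivable, then $z\in\mathrm{hull}_{\rm fin}(K)$. If $\ell$ is valid at $q$ and $\ell(v)<0$, then $z\notin\mathrm{hull}_{\rm cl}(K)$.*

*Proof.* For the first claim, follow the derivation. Alice splits $z$ uniformly into the rule exit and the $k$ points $([q_j,M_jv],\mathbf e_q)$. At each of these, Bob splits $\mathbf e_q$ evenly into $2\mathbf e_q-\mathbf e_{q_j}$ and $\mathbf e_{q_j}$. The first outcome is a tick exit, and induction applies to the second.

For the second claim, let $Z$ be the envelope of $K$. By Lemma 5(2), every point of $Z$ satisfies

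$$\sum_q\mathrm{mass}(a_q)=1,\qquad\sum_qb_q=1,\qquad b_qa_p=0\quad\text{for }p\notin N[q].$$

If $b$ has two non-zero coordinates, then $a$ has a single non-zero block. So $Z$ is the union of the closed *pieces*

$$\mathcal A_q=Z\cap\{b=\mathbf e_q\},\qquad\mathcal B_p=Z\cap\{a=[p,v]\text{ for some }v\}.$$

The only intersections between distinct pieces are the sets $\mathcal B_p\cap\mathcal A_q$ with $p\in N[q]$. Write $Z_{p,q}=\{v:([p,v],\mathbf e_q)\in Z\}$. By Lemma 5(1), it suffices to prove that a form valid at $q$ is non-negative on $Z_{q,q}$. This follows by induction on validity from the next two steps.

*Tick step.* Suppose $\ell\ge0$ on $Z_{p,p}$. We show that $\ell\ge0$ on $Z_{p,q}$ whenever $q\to p$. Let $Y=\mathcal B_p\cup\bigcup_{q\to p}\mathcal A_q$, and let $Y'$ be the union of the other pieces. For a large constant $M$, put

$$\Phi=(1+b_p)\,\ell(a_p)+M\sum_{q\to p}b_q\,\mathrm{mass}(a_q).$$

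A point of $Y\cap Y'$ or of $Y\cap K$ is of one of four kinds.

- At a point $([p,v],\mathbf e_p)$ of $Z$, we have $\Phi=2\ell(v)\ge0$.
- At a point $([p',v],\mathbf e_q)$ with $p'\ne p$, we have $\Phi\in\{0,M\}$.
- At a tick exit in $\mathcal B_p$, we have $b_p=-1$ and $\Phi=0$.
- At a rule exit of a location $q\to p$, the second term is at least $M$, so $\Phi\ge0$.

Lemma 5(3) gives $\Phi\ge0$ on $Y$. At $([p,v],\mathbf e_q)$, this reads $\ell(v)\ge0$.

*Rule step.* Suppose each successor $p$ of $q$ has a form $\ell_p$ that is non-negative on $Z_{p,q}$. Suppose also that $\ell\ge\sum_j\ell_{q_j}\circ M_j$ on the cone of each rule of $q$. We show that $\ell\ge0$ on $Z_{q,q}$. Let $k_p$ be the number of successors in the unique rule of $q$ that mentions $p$, and put

$$\Phi=b_q\Big(\ell(a_q)+\sum_{q\to p}(k_p+1)\,\ell_p(a_p)\Big).$$

Let $Y=\mathcal A_q\cup(\mathcal B_q\cap\{b_q\ge0\})$. Let $Y'$ be the union of $\mathcal B_q\cap\{b_q\le0\}$ and the other pieces. A point of $Y\cap Y'$ either has $b_q=0$, or is $([p,v],\mathbf e_q)$ with $q\to p$. In both cases $\Phi\ge0$. The points of $Y\cap K$ are rule exits of $q$, where

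$$\Phi=(k+1)\Big(\ell(v)-\sum_j\ell_{q_j}(M_jv)\Big)\ge0.$$

Lemma 5(3) gives $\Phi\ge0$ on $Y$, and hence $\ell\ge0$ on $Z_{q,q}$. ∎

### 4.3 Undecidability of Pure-State Conversion

Two-counter machines simulate Turing machines on computably encoded inputs [18]. So there is one such machine for which no decidable set contains all accepted inputs and no rejected input. We fix it, with its input in the first counter.

**Theorem 15 (Undecidability).** *There are an integer $n$, a pure state $\varphi\in(\mathbb C^n)^{\otimes3}$, and a computable sequence of pure states $\psi_k$ in the same space, all with algebraic amplitudes, such that no decidable set $D$ satisfies*

$$\{k:\psi_k\to_{\rm fin}\varphi\}\ \subseteq\ D\ \subseteq\ \{k:\psi_k\to_{\rm cl}\varphi\}.$$

*In particular, $\to_{\rm fin}$, $\to_\omega$ and $\to_{\rm cl}$ are undecidable.*

*Proof.* Let $K$ be the configuration of the fixed machine and $q_0$ its initial state. Put

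$$v_k=\frac{(1,k,k^2,0,0)}{1+k^2},\qquad z_k=([q_0,v_k],\mathbf e_{q_0}).$$

Scale $K$ and the $z_k$ by $1/3$, so that they lie in the box, and let $\psi_k=\psi_{z_k}$. We combine Lemmas 13 and 14 with Theorem 10. If the machine accepts $k$, then $\psi_k\to_{\rm fin}\varphi$. If it rejects $k$, then $\psi_k\to_{\rm cl}\varphi$ fails. So $D$ would separate accepted from rejected inputs. ∎

**Corollary 16.** *No computable function of $k$ bounds the number of rounds needed by those $\psi_k$ that satisfy $\psi_k\to_{\rm fin}\varphi$. For every $r$, some state of $(\mathbb C^n)^{\otimes3}$ needs exactly $r$ rounds to reach $\varphi$.*

*Proof.* By Carathéodory's theorem, membership in $\mathrm{hull}_r(K)$ is expressed by a first-order formula over the reals, computable from $r$. It is therefore decidable. Given a computable bound $r(k)$, Theorem 10 would make $\psi_k\to_{\rm fin}\varphi$ equivalent to $z_k\in\mathrm{hull}_{r(k)}(K)$. This contradicts Theorem 15.

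In particular, the optimal number of rounds is unbounded. If a state needs exactly $r\ge1$ rounds, then some outcome of the first measurement of an optimal protocol needs exactly $r-1$. Local ranks do not increase, so that outcome lies in $(\mathbb C^n)^{\otimes3}$ up to local isometries. ∎

## 5 Conclusion

In this paper, we showed that a conversion between pure tripartite states can enforce any finite rational set of classical exits. As a result, such a conversion can require an unbounded loop around dynamic lifting, and no effective analogue of Nielsen's theorem exists for three parties.

Our local dimensions are very large. We do not determine the smallest dimension in which these phenomena occur, nor whether they occur when each party holds one qubit. We also leave open whether $\to_\omega$ and $\to_{\rm cl}$ differ on pure states.

## A Remaining Proofs

### A.1 End of the Proof of Lemma 5(3)

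We keep the notation $z,\delta,F,F',N,h$ of that proof.

**Trees from the envelope.** For any point $x$, let $e_0(x)$ be the infimum of the expected distance from the leaves to $K$, over all finite splitting trees rooted at $x$. Translating a tree shows that $e_0$ is 1-Lipschitz. Grafting shows that it is separately convex. It is non-negative and zero on $K$, so it is admissible, and $e_0(z)=0$. We work with trees rooted at $z$ whose expected distance $\varepsilon$ tends to 0.

**Small steps.** Fix $\rho>0$. We may assume that each edge changes the label by at most $\rho$. Indeed, first replace each split by binary splits. Then replace each binary split by a mean-preserving nearest-neighbour walk on a fine finite subdivision of its segment, containing the starting point. The walk is absorbed at the two ends with the original probabilities. Truncating it after sufficiently many steps changes $\varepsilon$ arbitrarily little.

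**Bounded labels.** Take $\rho\le1$, and stop a branch when its distance to the convex hull of $K$ first exceeds 1. This distance is convex, so the stopped branches have total weight at most $\varepsilon$. All labels now lie within distance 2 of that convex hull, and the expected distance to $K$ still tends to 0. Thus $e(z)=0$ for any $R$ containing this neighbourhood. By uniform continuity on $R$, the expected value of $h$ at the leaves also tends to 0.

**The contradiction.** Since $\Phi+\delta+h>0$ on the compact set $\partial N$, we can choose $\rho$ so that the same inequality holds within distance $\rho$ of $\partial N$. Stop each branch when it first leaves $N$. At the newly stopped nodes, $\Phi+\delta+h>0$.

The other leaves are original leaves lying in $N$. On $K\cap\overline N$ we have $\Phi>-\delta$, because $K$ avoids $F$ and $\overline N$ avoids $F'$. So the compact set $\overline N\cap\{\Phi\le-\delta\}$ is at positive distance from $K$, and the original leaves in it have total weight $o(1)$. Taking expectations over the stopped tree, we obtain

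$$\mathbb E\,\Phi+\delta+\mathbb E\,h\ge-o(1).$$

Now $\mathbb E\,\Phi=\Phi(z)$, since $\Phi$ is multi-affine. Stopping can only decrease $\mathbb E\,h$, since $h$ is separately convex, so $\mathbb E\,h=o(1)$. Hence $\Phi(z)\ge-\delta$, contrary to the choice of $z$. ∎

### A.2 Shape of the Leaves

**Lemma 17.** *Suppose that local channels take $\psi(P)$ to fidelity at least $1-\eta$ with $\varphi$. For small enough $\eta$,*

$$P_i(g,h)=\overline{d_i(g)}\,d_i(h)\,H_i'(\pi g,\pi h),\qquad d_A(g)\,d_B(g)\,d_C(g)=\lambda\ne0\ \text{ for all }g,\tag{3}$$

*where $\pi$ is a permutation and $H_i'\to H_i$ as $\eta\to0$, uniformly in $P$. If $\eta=0$, one can take $H_i'=H_i$.*

*Proof.* Suppose first that local channels turn a unit vector $\xi\in(\mathbb C^n)^{\otimes3}$ exactly into $\varphi$. Their dilations turn $\xi$ into $\varphi\otimes\zeta$ for some $\zeta$. Since $\varphi$ already has local ranks $n$, the vector $\zeta$ is a product. So $\xi$ and $\varphi$ differ by local unitaries.

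Now take any sequence of triples $P$ with $\eta\to0$. Unit vectors and channels form compact sets, so there are unitaries $U_i$ with $(\bigotimes_iU_i)\psi(P)\to\varphi$. Let $E_i$ be $H_i^{-1/2}U_i\sqrt{P_i}$, rescaled so that $(\bigotimes_iE_i)\Omega\to\Omega$.

We use Jennrich's argument [9]. Contract the third factor with the covectors $(1,\dots,1)$ and $(1,2,\dots,n)$. This gives matrices

$$J=E_A\Delta E_B^{\mathsf T}\to1,\qquad J'=E_A\Delta'E_B^{\mathsf T}\to\mathrm{diag}(1,\dots,n),$$

with $\Delta,\Delta'$ diagonal. Eventually $J$ is invertible, and the columns of $E_A$ form an eigenbasis of $J'J^{-1}$. This matrix converges to a diagonal matrix with simple spectrum. After reordering and rescaling, the columns therefore converge to the standard basis.

By symmetry, $E_i=B_iS_i$ for each party, with $B_i\to1$ and $S_i$ an invertible monomial matrix. The vector $(\bigotimes_iS_i)\Omega$ has $n$ non-zero coordinates and converges to $\Omega$. So the three permutations eventually agree, and the coefficients tend to 1. Moving a diagonal factor from $S_A$ to $B_A$ makes these coefficients equal to 1.

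Undoing the rescaling gives Eq. (3) with $H_i'=B_i^\dagger H_iB_i$. Since the sequence was arbitrary, the convergence is uniform. If $\eta=0$, then $J'J^{-1}$ is exactly diagonal, and we can take $B_i=1$. ∎

### A.3 Proof of Lemma 9

Fix a finite protocol, and abbreviate $G(y)$ to $(G_A,G_B,G_C)$. At a node, let $L_i$ be the product of the Kraus operators applied so far by party $i$, and put $P_i=\sqrt{G_i}\,L_i^\dagger L_i\sqrt{G_i}$. The node has probability $\mathrm{pr}(P)/\mathrm{pr}(G)$. When this is positive, its state is $\psi(P)$ up to local isometries.

The operator $\bigotimes_iP_i$ at a node is the sum of those at its children. The same additivity therefore holds for $\mathrm{pr}$ and for

$$\mu=\prod_i\frac{\mathrm{tr}P_i}n,\qquad\nu=\prod_iP_i(0,0).$$

At the root, $\mu=\nu=1$. Delete the nodes with $\mu=0$. The weights $\mu$ and the labels $(nP_i/\mathrm{tr}P_i)_i$ form a splitting tree with root $G$. Its labels lie in a fixed compact set.

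**Exact protocols.** A node of positive probability lies above a leaf of the form (3), so its three matrices are invertible. Each remaining child then has two invertible matrices and one non-zero matrix, and so has positive probability. By induction, every leaf has the form (3) with $H_i'=H_i$.

At a leaf, let $\mathrm{AM}_i$ and $\mathrm{GM}_i$ be the arithmetic and geometric means of the numbers $|d_i(g)|^2$. Then

$$\nu=|\lambda|^2=\prod_i\mathrm{GM}_i\ \le\ \prod_i\mathrm{AM}_i=\mu.\tag{4}$$

Both sides sum to 1 over the leaves, so equality holds at each leaf. Each $|d_i|$ is therefore constant, and the label lies in $\mathcal O$.

**Approximate protocols.** Consider protocols of fidelity at least $1-\varepsilon$, with $\varepsilon\to0$. Call a leaf *good* if it has positive probability and fidelity at least $1-\sqrt\varepsilon$. The other leaves have total probability at most $\sqrt\varepsilon$. Call a node *healthy* if it has positive probability and at least half of that probability goes to good leaves. For small $\varepsilon$, the root is healthy.

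At a good leaf, Eq. (3) holds with $\frac12\le H_i'\le2$. Hence $\bigotimes_iP_i\ge\frac18|\lambda|^2\,|000\rangle\langle000|$ and $\mathrm{pr}\le8n|\lambda|^2$. Summing over good leaves, we find that at a healthy node the $P_i$ are invertible and

$$\bigotimes_iP_i\ \ge\ \frac{\mathrm{pr}}{128n}\,|000\rangle\langle000|.\tag{5}$$

For positive definite $M$ and $t>0$, the inequality $M\ge t|0\rangle\langle0|$ is equivalent to $M^{-1}(0,0)\le1/t$. Put $\kappa_i=P_i(0,0)\,P_i^{-1}(0,0)$, which is at least 1. Whenever $P_j$ is invertible, bounding it below by $|0\rangle\langle0|/P_j^{-1}(0,0)$ gives

$$\nu\le\kappa_j\,\mathrm{pr}.\tag{6}$$

At a healthy node, Eqs. (5) and (6) yield

$$\kappa_A\kappa_B\kappa_C\le128n\,\nu/\mathrm{pr}\le128n\,\kappa_j\qquad\text{for every }j.$$

So every $\kappa_i$ is at most $128n$ there.

Cut each branch at its first unhealthy node. The cut nodes have total probability at most $2\sqrt\varepsilon$. Each shares two of its matrices with its healthy parent, so it satisfies $\nu\le128n\,\mathrm{pr}$ by Eq. (6). The cut nodes therefore have total $\nu$ equal to $o(1)$. The remaining leaves are good, and their total $\nu$ is $1-o(1)$.

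At these leaves, Eq. (4) becomes

$$\nu/\mu=(1+o(1))\prod_i\mathrm{GM}_i/\mathrm{AM}_i\ \le\ 1+o(1).$$

The total of $\mu$ over all leaves is 1. So, outside a set of leaves of weight $o(1)$, the leaf is good and each ratio $\mathrm{GM}_i/\mathrm{AM}_i$ is $1-o(1)$. Since $n$ is fixed, this forces $|d_i(g)|^2/\mathrm{AM}_i\to1$ for all $g$. The label is then within $o(1)$ of $\mathcal O$.

By compactness, a subsequence of the laws converges weakly to a measure on $\mathcal O$. Thus $G\in\mathrm{hull}_{\rm cl}(\mathcal O)$. ∎
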